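\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{indentfirst}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\F}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\T}{\mathcal T}
\newcommand{\E}{\mathbb E}

\begin{document}
\title{\Large Note on the largest polychromatic thresholds\\ of hereditary hypergraph families}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M(h)$ be the supremum of $m_3$ over hereditary families of hypergraphs with $m_2\le h$. P\'alv\"olgyi proved that $M(h)\ge\frac83h-O(1)$. We show that for large $h$,
\[
\tfrac15h^{5/3}\le M(h)\le 2^{O(\log^5h)}.
\]
Both bounds extend to $k$ colors. The threshold $m_k$ can be as large as $\frac15m_2^{5/3}\lfloor\log_3k\rfloor$, and it is always at most quasipolynomial in $k$ and $m_2$. For the family that gives the lower bound, we determine $m_3$ up to a constant factor.
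\end{abstract}

\noindent\textbf{Mathematics Subject Classification (MSC):} 05C15, 05C65

\medskip

We begin with the terminology. Hypergraphs are finite, and $\log$ has base two. The trace $\HH[X]$ is obtained by intersecting each edge of $\HH$ with $X$. A family $\F$ is hereditary if it is closed under traces and subhypergraphs. A $k$-coloring of the vertices is polychromatic if all $k$ colors occur in each edge. The threshold $m_k(\F)$ is the least $m$ such that a member of $\F$ has a polychromatic $k$-coloring whenever all its edges have at least $m$ vertices, and it is infinite if there is no such $m$. By $m_k(\HH)$ we mean the threshold of the smallest hereditary family containing $\HH$. Merging colors shows that $m_k\le m_{k+1}$.

Berge \cite{Ber72} proved that $m_2=2$ implies $m_k=k$. P\'alv\"olgyi found a family with $m_2=3$ and $m_3=6$ \cite{PalI}, then families with $m_3\ge2m_2$ \cite{PalII}. His Theorem~1 in \cite{PalIII} gives, for each $h\ge4$, a hypergraph of uniformity $2(h-1)+2\lfloor(h-1)/3\rfloor$ that has $m_2\le h$ and no polychromatic $3$-coloring. In the opposite direction, Conjecture~1 of \cite{PalI} says that $m_k$ is finite whenever $m_2$ is. The survey \cite[Section~2]{survey} leaves open whether $m_k=O(km_2)$, and whether $m_k$ is at least bounded by a polynomial in $k$ and $m_2$. Our construction rules out the first of these two bounds, already for $k=3$.

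\begin{thm}\label{thm:construction}
Let $h\ge2$ and $b,j\ge1$ be integers with $t=2b^2(b-1)\le h-1$, and put
\[
s=b^2(h-1-t)+t.
\]
There is a $js$-uniform hypergraph $\HH$ with $m_2(\HH)\le h$ that has no polychromatic $3^j$-coloring.
\end{thm}

For $b=2$ we get $s=4h-28$, which exceeds the uniformity in \cite{PalIII} for all $h\ge20$. For $b=\lfloor(h/5)^{1/3}\rfloor$ we get $s=(3\cdot5^{-5/3}+o(1))h^{5/3}$, and $3\cdot5^{-5/3}>1/5$.

Our main result bounds what any construction can achieve.

\begin{thm}\label{thm:upper}
If $\F$ is hereditary and $m_2(\F)\le h$, where $h\ge2$, then
\[
m_3(\F)\le 2^{O(\log^5h)}
\qquad\text{and}\qquad
m_k(\F)\le 2^{O(\log^{13}(kh))}\quad\text{for every }k\ge3.
\]
The implied constants are absolute.
\end{thm}

In particular, Conjecture~1 of \cite{PalI} holds. The two theorems give the bounds in the abstract. We have not been able to decide whether the true growth is polynomial. We can, however, close the gap for the method behind Theorem~\ref{thm:construction}. Its hypergraphs are $2$-colored by a greedy rule based on tournaments. Section~\ref{sec:construction} defines the hereditary family $\T_h$ of all hypergraphs to which this rule applies.

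\begin{thm}\label{thm:sharp}
We have $m_2(\T_h)=h$ for $h\ge2$, and $\frac15h^{5/3}\le m_3(\T_h)\le5h^{5/3}$ for all large $h$.
\end{thm}

\section{The construction}\label{sec:construction}

Suppose that the vertices of $\HH$ are linearly ordered and that each vertex $v$ comes with a tournament $T_v$ on some of the earlier vertices. For $u\in T_v$, let $C_v(u)$ consist of $u$ and the vertices that beat $u$ in $T_v$. On each edge $E$ define a graph $G_E$, in which $u<v$ are adjacent if $u\in T_v$ and $C_v(u)\subseteq E$. We put $\HH$ in $\T_h$ if the order and the tournaments can be chosen so that no $G_E$ has an independent set of size $h$.

\begin{lem}\label{lem:family}
For $h\ge2$, the family $\T_h$ is hereditary and $m_2(\T_h)=h$.
\end{lem}

\begin{proof}
Deleting edges preserves the definition. For a trace $\HH[X]$, restrict the order and the tournaments to $X$. Two vertices of $E\cap X$ that are adjacent in $G_E$ remain adjacent in $G_{E\cap X}$. So the family is hereditary.

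Color the vertices of a member of $\T_h$ red and blue in order. On reaching $v$, call $u\in T_v$ urgent if $C_v(u)$ is monochromatic. If $u$ and $u'$ are urgent and $u$ beats $u'$, then $u\in C_v(u')$. Hence all urgent vertices have the same color, and we give $v$ a color that no urgent vertex has. An edge $E$ of size at least $h$ has adjacent vertices $u<v$. If $E$ were monochromatic, then $u$ would have been urgent at $v$, which is impossible. Thus $m_2(\T_h)\le h$. Equality holds because $\T_h$ contains all $(h-1)$-uniform hypergraphs.
\end{proof}

We obtain members of $\T_h$ from a game in which points are created and colored by elements of $\mathbb Z_3$. Certain monochromatic sets are called chains. Initially the only chain is the empty set, which counts as a chain of every color. In a move, Builder names chains $Y_0,Y_1,Y_2$ of colors $0,1,2$. Painter then gives a color $i$ to a new point $v$. The set $Y_i\cup\{v\}$ becomes a chain, and all old chains remain available. We call $Y_{i-1}$ the \emph{debt} of $v$. The debt of a collection of chains is the union of the debts of their points.

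\begin{lem}\label{lem:game}
For all $p,b\ge1$, Builder can force, in a bounded number of moves, $p$ pairwise disjoint chains of size $b^2$ and of the same color whose debt has at most $2b^2(b-1)$ points.
\end{lem}

\begin{proof}
We use the following consequence of a theorem of Erd\H os \cite{Erd64}. For every $n$ there is an $N$ such that every $3$-coloring of a product of three $N$-sets is constant on a product of three $n$-subsets.

Builder keeps a bundle of disjoint chains $Y_i(x)$, $x\in A_i$, of a common size $\ell_i$ in each color $i$. At first these are copies of the empty chain. He plays in phases. In a phase he lengthens the chains of one bundle, say bundle $i$, by $b$ points each, and adds at most $\ell_{i-1}+b(b-1)$ points to its debt. The other two bundles keep their old chains. The sets $A_i$ shrink, but they stay as large as we wish if they were large enough before.

During a phase he keeps three counters $c_i$, initially zero, and the following data.
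\begin{enumerate}
\item For $x\in A_i$ and $y\in A_{i-1}$, a chain $Y_i(x,y)$ that extends $Y_i(x)$ by $c_i$ new points. Different pairs $(x,y)$ have no new point in common.
\item For $y\in A_{i-1}$, a set $D_i(y)$ of at most $c_i(b-1)$ points. For every $x$, the debts of the new points of $Y_i(x,y)$ lie in $Y_{i-1}(y)\cup D_i(y)$.
\end{enumerate}
While all counters are below $b$, he plays a round. For each $(x_0,x_1,x_2)\in A_0\times A_1\times A_2$ he makes one move, naming
\[
Y_0(x_0,x_2),\qquad Y_1(x_1,x_0),\qquad Y_2(x_2,x_1).
\]
He shrinks the three index sets so that Painter gave the same answer $i$ on all remaining triples, and he fixes $z\in A_{i+1}=A_{i-2}$. Then he extends each $Y_i(x,y)$ by the point created for the triple with $x_i=x$, $x_{i-1}=y$ and $x_{i-2}=z$. The debt of this point is $Y_{i-1}(y,z)$, which does not depend on $x$. So it suffices to add the $c_{i-1}\le b-1$ new points of $Y_{i-1}(y,z)$ to $D_i(y)$ and to increase $c_i$ by one.

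After at most $3b-2$ rounds some $c_i$ equals $b$. Builder fixes $y\in A_{i-1}$ and takes the chains $Y_i(x,y)$, $x\in A_i$, as his new bundle of color $i$. The additional debt lies in $Y_{i-1}(y)\cup D_i(y)$, as promised.

He stops when some $\ell_i$ reaches $b^2$, which takes at most $3b-2$ phases. Until then all sizes are at most $b(b-1)$. Each of the $b$ phases that lengthened this bundle therefore added at most $2b(b-1)$ points to its debt. Since the number of rounds is bounded, the initial index sets can be chosen so that $p$ chains remain.
\end{proof}

We turn the strategy into a hypergraph by using its game tree. This is a standard step; compare the tree hypergraphs of Pach, Tardos, and T\'oth \cite{PTT09} and the game graphs of Krawczyk and Walczak \cite{KW17}.

\begin{proof}[Proof of Theorem~\ref{thm:construction}]
Let Painter answer with words in $\mathbb Z_3^j$. Builder plays $j$ games one after another. In game $g$ he regards the $g$-th letter of an answer as the color, and he follows a fixed strategy from Lemma~\ref{lem:game} with $p=h-1$. Suppose that the resulting chains have color $i_g$. Let $E_g$ consist of $h-1-t$ of these chains and exactly $t$ further points. The further points are the debt of the chosen chains, padded if necessary with points of the other $t$ chains. Then $|E_g|=s$, and no point of $E_g$ has $g$-th letter $i_g+1$. Thus $E=E_1\cup\dots\cup E_j$ misses the word $(i_1+1,\dots,i_j+1)$.

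The vertices of $\HH$ are the sequences of answers after which another move is made, and each vertex stands for the point created in that move. Every complete play contributes its set $E$ as an edge. Given a coloring of $\HH$ by $\mathbb Z_3^j$, let Painter always answer with the color of the current vertex. The edge of this play misses a color.

It remains to show that $\HH\in\T_h$. Order the vertices so that shorter sequences come first. Let $v$ be a move of game $g$ in which Builder names $Y_0,Y_1,Y_2$, and put $Z=E_1\cup\dots\cup E_{g-1}$. These sets are determined by $v$. Define $T_v$ on $Z\cup Y_0\cup Y_1\cup Y_2$ so that $Z$ beats all three chains and $Y_{i-1}$ beats $Y_i$ for each $i$. Orient the other pairs arbitrarily. We have $C_v(u)\subseteq Z$ for $u\in Z$, and $C_v(u)\subseteq Z\cup Y_{i-1}\cup Y_i$ for $u\in Y_i$.

By the first inclusion, points of $E$ from different games are adjacent in $G_E$. By the second, each chosen chain is a clique, since its debt lies in $E$. An independent set thus lies in a single $E_g$ and has at most $(h-1-t)+t$ points. Lemma~\ref{lem:family} finishes the proof.
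\end{proof}

\section{The limit of the construction}\label{sec:sharp}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Only the upper bound remains. Put $a=h-1$, fix an integer $b\ge1$, and let $\HH\in\T_h$. We color the vertices in order by $\mathbb Z_3$. Each vertex $v$ also gets a type in $\{0,1,-1\}$ and a set $P(v)$, which is empty unless stated otherwise. For a set $U$, write $P(U)=\bigcup_{u\in U}P(u)$.

On reaching $v$, write $i\to j$ if $T_v$ has a vertex $u$ of color $i$ such that $C_v(u)$ misses color $j$. We cannot have both $i\to j$ and $j\to i$, since one of the two witnesses beats the other. If some color has no outgoing arrow, give $v$ this color and type $0$. Otherwise the arrows are exactly $i\to i+\sigma$, $i\in\mathbb Z_3$, for some $\sigma=\pm1$, and $v$ gets type $\sigma$. In this case let $U_i(v)$ be the set of $u\in T_v$ of type $\sigma$ and color $i$ for which $C_v(u)$ misses color $i+\sigma$. If
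\begin{equation}\label{eq:active}
|U_{i-\sigma}(v)\setminus P(U_i(v))|\ge b
\end{equation}
for some $i$, call $v$ active, give it such a color $i$, and let $P(v)$ consist of $b$ elements of the set in \eqref{eq:active}. Otherwise call $v$ passive and color it arbitrarily.

Let $E$ be an edge that misses a color $j$. Below, adjacency refers to $G_E$, whose independent sets have size at most $a$. The vertices of $E$ of type $0$ and of a given color $i$ are independent, since an adjacent pair would give $i\to j$ at its later vertex. So $E$ has at most $2a$ vertices of type $0$.

Fix $\sigma=\pm1$ and put $i=j-\sigma$. Divide the vertices of $E$ of type $\sigma$ into the set $A$ of those of color $i$ and the set $K$ of those of color $i-\sigma=j+\sigma$. An adjacent pair in $K$ would give the arrow $j+\sigma\to j$ at a vertex of type $\sigma$. Hence $|K|\le a$.

At most $a$ vertices of $A$ have no earlier neighbor in $A$. Let $A'$ consist of the others, and let $v\in A'$. All earlier neighbors of $v$ in $A$ belong to $U_i(v)$. Take one of them, $u$. For $x\in U_{i-\sigma}(v)$ the set $C_v(x)$ misses color $i$, so $x$ beats $u$ and $x\in C_v(u)\subseteq E$. Therefore
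\begin{equation}\label{eq:kernel}
U_{i-\sigma}(v)\subseteq K\qquad\text{for all }v\in A'.
\end{equation}

An active $v\in A'$ thus has $P(v)\subseteq K$, and adjacent active vertices of $A'$ have disjoint sets $P$. Each element of $K$ lies in at most $a$ of these sets, so $A'$ has at most $a^2/b$ active vertices.

Put $Q=P(P(K))$, so that $|Q|\le ab^2$. Let $v\in A'$ be passive. Since \eqref{eq:active} fails for the color $i-\sigma$, inclusion \eqref{eq:kernel} shows that at most $b-1$ elements of $U_{i+\sigma}(v)$ lie outside $P(K)$. Since it also fails for the color $i+\sigma$,
\[
|U_i(v)\setminus Q|\le(b-1)+b(b-1)=b^2-1.
\]
The graph on the passive vertices of $A'\setminus Q$ can therefore be colored greedily with $b^2$ colors. It has at most $ab^2$ vertices, and $A'$ has at most $2ab^2$ passive vertices.

Summing over the three types gives $|E|\le6a+2a^2/b+4ab^2$. For $b=\lceil(a/4)^{1/3}\rceil$ this is $(3\cdot4^{1/3}+o(1))h^{5/3}$, and $3\cdot4^{1/3}<5$.
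\end{proof}

\section{The upper bound for all families}\label{sec:upper}

Throughout this section $\HH$ is a hypergraph on $V$ with $m_2(\HH)\le h$, where $h\ge2$. To \emph{split} a set $X\subseteq V$ is to $2$-color it so that $E\cap X$ has both colors for every edge $E$ with $|E\cap X|\ge h$. Every set can be split. An $\ell$-bit labeling is a map $c\colon V\to\{0,1\}^\ell$, and $|c(E)|$ is the number of labels that $E$ sees.

The proof has three parts. First we find a short labeling in which each large edge, up to a prescribed size, sees many labels. Next we use splitting to shorten such a labeling until it becomes a polychromatic coloring. Finally a downward induction removes the restriction on the edge sizes.

The first lemma says that some pairs of vertices must have large codegree. Statements of this kind are familiar from the container method \cite{BMS15,ST15}, but we need one for arbitrary weights. As in the proof of the transversal bound in \cite{PalIII}, we apply the hypothesis to a random sample and treat the vertices in order of weight. The estimates themselves use entropy and a martingale.

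\begin{lem}\label{lem:codegree}
Put $r=9h$. Let $S$ be a random edge of $\HH$, with any distribution supported on edges of size $r$. Then
\[
\sum_{v\in V}\max_{u\ne v}\Pr(u,v\in S)\ge\gamma,
\qquad\text{where }\gamma=\frac1{16r^4(400r^2)^{2r}}.
\]
\end{lem}

\begin{proof}
Write $y(E)=\Pr(S=E)$, $d(v)=\Pr(v\in S)$, $d(u,v)=\Pr(u,v\in S)$ and $\mu(v)=\max_{u\ne v}d(u,v)$. Note that $\sum_vd(v)=r$. Order $V$ so that $d$ is nonincreasing. Independently of $S$, form $X$ by taking each vertex independently with probability $p=1/(4r^2)$, and split $X$ into red and blue by a fixed rule. Let $\xi_v\in\{\text{red},\text{blue},\text{absent}\}$ be the state of $v$, and let $\xi_{<v}$ list the states of the earlier vertices. Put $q_v=\Pr(v\in X\mid\xi_{<v})$, so that $\E q_v=p$.

We first show that $q_v$ is often of order $p$. Let $\eta$ be the binary entropy function, with natural logarithms. The entropy of $\xi_v$ given $\xi_{<v}$ is at most $\E\eta(q_v)+p\ln2$. The first $n$ states determine the first $n$ membership indicators of $X$, so their joint entropy is at least $n\eta(p)$. By the chain rule, all initial sums of the sequence $\E\eta(q_v)+p\ln2-\eta(p)$ are nonnegative. Since $d$ is nonincreasing, summation by parts gives
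\[
\sum_v\frac{d(v)}r\,\E\eta(q_v)\ge\eta(p)-p\ln2.
\]
Choose $v$ with probability $d(v)/r$, independently of $X$, and let $z=q_v/p$. Then $\E z=1$. The inequalities $\eta(q)\le q\ln(1/q)+q$ and $\eta(p)\ge p\ln(1/p)+p-p^2$ yield
\[
\E(z\ln z-z+1)\le\ln2+p<0.7.
\]
The function $z\ln z-z+1$ is nonnegative, and it exceeds $0.9$ on $[0,1/50]$. Hence $\Pr(z>1/50)\ge2/9$.

Call $v$ \emph{good} if $g_v=\Pr(\xi_v=\text{red}\mid\xi_{<v})$ is at least $p/100$. Call it \emph{bad} if it is not good and $q_v>1/2$, and \emph{neutral} otherwise. After exchanging red and blue if necessary, the last estimate and Markov's inequality give
\begin{equation}\label{eq:goodbad}
\sum_vd(v)\Pr(v\text{ is good})\ge\frac r9=h,
\qquad
\sum_vd(v)\Pr(v\text{ is bad})\le2pr=\frac1{2r}.
\end{equation}

Now we change the measure. Define
\[
\omega_v=
\begin{cases}
\mathbf 1[\xi_v=\text{red}]/g_v&\text{if $v$ is good},\\
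\mathbf 1[\xi_v=\text{absent}]/(1-q_v)&\text{if $v$ is neutral},\\
1&\text{if $v$ is bad}.
\end{cases}
\]
Then $\E(\omega_v\mid\xi_{<v})=1$ and $0\le\omega_v\le\Lambda$, where $\Lambda=400r^2$. So $\prod_{v\in S}\omega_v$ is the density of a new probability measure $\Pr^*$ on the pairs $(S,X)$. If an event $A$ is determined by $\xi_{<v}$, then averaging out the factors from $v$ onwards gives
\[
{\Pr}^*(v\in S,\ A)=\E(\mathbf 1_AW_v),
\qquad\text{where }
W_v=\sum_{E\ni v}y(E)\prod_{u\in E,\ u<v}\omega_u.
\]
Put $\delta=\sum_v\E|W_v-d(v)|$. By \eqref{eq:goodbad}, under $\Pr^*$ the expected number of good vertices in $S$ is at least $h-\delta$, and that of bad vertices is at most $1/(2r)+\delta$. Also, under $\Pr^*$ the good vertices of $S$ are red and its neutral vertices are absent. If $S$ has no bad vertex, then $S\cap X$ is monochromatic, so $S$ has at most $h-1$ good vertices. It follows that
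\[
h-\delta\le h-1+r\Bigl(\frac1{2r}+\delta\Bigr),
\qquad\text{and hence}\qquad\delta\ge\frac1{4r}.
\]

On the other hand, telescoping the products gives
\[
W_v-d(v)=\sum_{u<v}(\omega_u-1)\sum_{E\ni u,v}y(E)\prod_{x\in E,\ x<u}\omega_x.
\]
The terms of the outer sum are martingale differences, and the term of $u$ has absolute value at most $\Lambda^rd(u,v)$. Therefore
\[
\E(W_v-d(v))^2\le\Lambda^{2r}\sum_{u<v}d(u,v)^2\le\Lambda^{2r}r\,d(v)\mu(v).
\]
By Cauchy--Schwarz, $\delta\le r\Lambda^r\bigl(\sum_v\mu(v)\bigr)^{1/2}$. Comparing the two bounds on $\delta$ proves the lemma.
\end{proof}

\begin{cor}\label{cor:labels}
For every $N\ge2$ there is a labeling $c$ with $O(h\log(hN))$ bits such that $|c(E)|\ge|E|/(9h)$ for all edges $E$ of size at most $N$.
\end{cor}

\begin{proof}
Keep $r$ and $\gamma$ from Lemma~\ref{lem:codegree}, and put $\gamma'=\gamma N^{-r}/3$. Let $\mathcal S$ consist of the $r$-subsets of the edges of size at most $N$. We may assume that $\mathcal S$ is nonempty. For each $S\in\mathcal S$ fix such an edge $E_S\supseteq S$.

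Take any distribution on $\mathcal S$. If $R$ contains each vertex independently with probability $1/N$, then $\Pr(E_S\cap R=S)\ge N^{-r}/3$ for each $S$. So for some $R$, the members of $\mathcal S$ that are edges of $\HH[R]$ have total probability at least $N^{-r}/3$. Apply Lemma~\ref{lem:codegree} in $\HH[R]$ to the conditional distribution. We obtain a map $\pi\colon V\to V$ without fixed points such that, in the original distribution, $|\{v\in S:\pi(v)\in S\}|$ has mean at least $\gamma'$.

By the minimax theorem there is a random map $\pi$ without fixed points for which this count has mean at least $\gamma'$ for every fixed $S\in\mathcal S$. Draw an arc from $v$ to $u$ if $\Pr(\pi(v)=u)\ge\gamma'/r^2$. Every $S\in\mathcal S$ contains an arc. All outdegrees are at most $r^2/\gamma'$, so the underlying graph has a proper coloring with at most $2r^2/\gamma'+1=(hN)^{O(h)}$ colors. No color occurs $r$ times in an edge of size at most $N$, and we use these colors as labels.
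\end{proof}

We next shorten the labels step by step, in the spirit of the color reduction of Cole and Vishkin \cite{CV86}. Each step offers two outcomes for an edge. Either it still sees many of the new labels, or it sees all values of a much shorter auxiliary labeling. From now on $L\ge2$ is an integer with $h\le2^L$.

\begin{lem}\label{lem:step}
Let $\beta,D,j,J$ be positive integers with $J\ge jL$, and put $B=2^\beta hD$. For every $\beta D$-bit labeling $c$ there are a $JD$-bit labeling $c'$ and a $j$-bit labeling $f$ with the following property. If a nonempty edge $E$ satisfies $|c(E)|\ge B^J|c'(E)|$, then $f$ takes each of its $2^j$ values at least $2^{J-jL}$ times on $E$.
\end{lem}

\begin{proof}
Read the labels of $c$ as words of length $D$ over an alphabet of size $2^\beta$. Given $X\subseteq V$ and $0\le d<D$, partition $X$ according to the first $d$ letters and split each part. This gives every vertex of $X$ a bit, which we call bit $d$. The \emph{children} of $X$ are the classes of vertices that agree in all $D$ bits. Start from $V$ and form $J$ generations of children. Let $c'(v)$ list the $JD$ bits that $v$ receives.

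Fix an edge $E$ and a class $X$, and suppose that $F=E\cap X$ has $|c(F)|\ge h$. We claim that for some $d$, each of the two parts into which bit $d$ divides $F$ sees at least $|c(F)|/B$ labels of $c$. Call a prefix heavy if at least $h$ words of $c(F)$ begin with it. The empty prefix is heavy, and a whole word is not. Assign each word of $c(F)$ to its longest heavy prefix. A prefix receives at most $2^\beta(h-1)$ words, so at least $|c(F)|/B$ heavy prefixes have the same length $d$. The part of $X$ belonging to each of them has at least $h$ vertices of $E$, and these take both values of bit $d$. This proves the claim.

For a class $X$ that meets $E$, put $\rho(X)=|c(E\cap X)|/|c'(E\cap X)|$. Suppose that $X$ is not in the last generation and that $\rho(X)\ge B$. Then the claim applies. Fix either value of bit $d$ and sum over the children $X'$ with this value. Different children have disjoint sets of $c'$-labels, so
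\[
\sum_{X'}|c(E\cap X')|\ge\frac{|c(E\cap X)|}B,
\qquad
\sum_{X'}|c'(E\cap X')|\le|c'(E\cap X)|.
\]
One of these children therefore meets $E$ and has $\rho(X')\ge\rho(X)/B$. We get one such child for each value of the bit. Consequently, if $\rho(V)\ge B^J$, we can select a complete binary tree of depth $J$ of classes that all meet $E$.

We now define $f$, without reference to $E$. For $0\le i\le j$, let $\mathcal P_i$ be the partition of $V$ into the classes of generation $J-iL$. For $i=1,\dots,j$, group the vertices by their class in $\mathcal P_i$ and by the first $i-1$ bits of $f$. Split each group to obtain the $i$-th bit of $f$.

Assume $\rho(V)\ge B^J$. We show by induction that in each selected class of $\mathcal P_i$, the vertices of $E$ show all $2^i$ patterns in the first $i$ bits. For $i=0$ this only says that the class meets $E$. For $i\ge1$, a selected class of $\mathcal P_i$ contains $2^L\ge h$ selected classes of $\mathcal P_{i-1}$. Each of its $2^{i-1}$ groups thus contains at least $h$ vertices of $E$, and these take both values of the next bit. Finally, $\mathcal P_j$ has $2^{J-jL}$ selected classes.
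\end{proof}

\begin{lem}\label{lem:compress}
Let $c$ be a labeling with at most $2^L$ bits.
\begin{enumerate}
\item Some $3$-coloring of $V$ is polychromatic on all edges $E$ with $|c(E)|\ge2^{36L^5}$.
\item Some $2^L$-coloring of $V$ is polychromatic on all edges $E$ with $|c(E)|\ge2^{1024L^{13}}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $j\ge2$ and $J\ge jL$, and put $\beta=2J$. Pad $c$ to a labeling $c_0$ with $2^L\beta$ bits. For $i=1,\dots,L$, apply Lemma~\ref{lem:step} to $c_{i-1}$ with $D=2^{L-i+1}$. This gives a labeling $c_i$ with $2^{L-i}\beta$ bits and a $j$-bit labeling $f_i$. In each application $B\le2^{2J+2L}\le2^{3J}$. If a nonempty edge $E$ fails the condition of Lemma~\ref{lem:step} every time, then
\[
|c(E)|<2^{3J^2L}|c_L(E)|\le2^{3J^2L+2J}\le2^{4J^2L}.
\]
So whenever $|c(E)|\ge2^{4J^2L}$, some $f_i$ takes each of its values at least $2^{J-jL}$ times on $E$. The index $i$ depends on $E$, so we pass to the $jL$-bit labeling $g=(f_1,\dots,f_L)$.

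For the first part take $j=L$ and $J=3L^2$, so that $4J^2L=36L^5$. On an edge $E$ as above, some $f_i$ takes each of $2^L$ values at least $2^{2L^2}$ times, while $g$ has only $2^{L^2}$ values. Hence at least $2^L\ge h$ classes of $g$ contain at least $2^{L^2}\ge h$ vertices of $E$ each. Split every class of $g$ into red and blue. Then $E$ has at least $h$ vertices of each color. Splitting the set of all red vertices gives the required $3$-coloring.

For the second part take $j=16L^5$ and $J=16L^6$, so that $4J^2L=1024L^{13}$. Now $g$ has $16L^6$ bits, and each edge under consideration has $|g(E)|\ge2^{16L^5}$. Apply Lemma~\ref{lem:step} once more, to $g$, with the new parameters $\beta=D=4L^3$, $j=L$ and $J=L^2$. Here $B\le2^{8L^3}$, and the resulting labeling $g'$ has $4L^5$ bits. Thus
\[
B^J|g'(E)|\le2^{12L^5}\le|g(E)|,
\]
and the $L$-bit labeling $f$ from this application takes all its values on $E$.
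\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $\HH\in\F$. Put $T(L)=2^{1024L^{13}}$ and $L_0=\max\{\lceil2\log h\rceil,C\}$, where $C$ is a large absolute integer. We claim that for each $L\ge L_0$, some $2^L$-coloring is polychromatic on all edges of size at least $9hT(L)$. Since $\HH$ is finite, this is vacuous for all large $L$, and we use downward induction.

Given $L\ge L_0$, put $L'=1024L^{13}$ and $N=9hT(L')$. The claim for $L'$ provides an $L'$-bit labeling in which every edge of size at least $N$ sees $2^{L'}=T(L)$ labels. Concatenate it with the labeling from Corollary~\ref{cor:labels} for this $N$. The result $c$ satisfies
\begin{equation}\label{eq:all}
|c(E)|\ge\min\{|E|/(9h),\,T(L)\}\qquad\text{for every edge }E.
\end{equation}
Its number of bits is $L'+O(h\log(hN))=O(hL^{169})$. As $h\le2^{L/2}$ and $L\ge C$, this is at most $2^L$. The second part of Lemma~\ref{lem:compress} now proves the claim for $L$.

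Taking $L=\max\{L_0,\lceil\log k\rceil\}$ gives $m_k(\F)\le9hT(L)=2^{O(\log^{13}(kh))}$. For three colors, apply the first part of Lemma~\ref{lem:compress} to the labeling in \eqref{eq:all} with $L=L_0$. This gives $m_3(\F)\le9h\cdot2^{36L_0^5}=2^{O(\log^5h)}$.
\end{proof}

\end{document}
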